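\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\interior}{int}

\title{Equipartition of a segment for several functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider finitely many functions of a subset of a segment, continuous with respect to the measure of the symmetric difference and otherwise arbitrary. We show that the segment splits, up to a null set, into $m$ open sets on which each of the functions takes equal values. The number $m$ need not be a prime power. It follows that any number of agents with continuous utilities, not necessarily additive or monotone, have an envy-free division of any non-atomic resource.
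\end{abstract}

\maketitle

\section{Introduction}

Existence theorems in fair division mostly come in two kinds. Those of the first kind give $m$ parts that agree in several prescribed quantities. For non-atomic measures such parts exist for every $m$ by the Lyapunov convexity theorem \cite{lyapunov1940,dubins-spanier1961}, and on a segment Alon's necklace theorem \cite{alon1987} also bounds the number of cuts. Non-additive quantities are treated by Borsuk--Ulam-type arguments, which need $m$ to be a prime power. Akopyan, Avvakumov, and Karasev \cite{aak2018} removed this restriction for convex partitions, and Avvakumov and Karasev \cite{ak-segment} removed it for partitions of a segment. Both results allow only one non-additive function.

Theorems of the second kind give envy-free divisions, in which none of $m$ agents prefers another agent's part to her own. The classical results \cite{stromquist1980,woodall1980} assume that nobody wants an empty part. Without such an assumption, existence was proved for $m=3$ in \cite{segal2018}, for prime $m$ and $m=4$ in \cite{meunier-zerbib2019}, and for prime powers in \cite{ak-degree}. Bogomolnaia and Moulin \cite{bogomolnaia-moulin} studied the general model in which a utility is any continuous function of a measurable set. They deduced from \cite{ak-segment} that, for every $m$, each agent can be given at least the utility of the best part of her worst partition, which is weaker than envy-freeness. The same two regimes, a single utility function or a prime power number of agents, appear in recent theorems on indivisible items \cite{dupre-igarashi2026,cookson2026}.

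In this paper we equalize any number of non-additive functions among any number of parts. Write $|A|$ for the Lebesgue measure of $A$. Let $\mathcal J$ be the space of Jordan measurable subsets of $[0,1]$, that is, sets whose boundary has measure zero, with the pseudometric $|A\triangle B|$.

\begin{theorem}
\label{theorem:main}
Let $m$ and $d$ be positive integers and let $f:\mathcal J\to\mathbb R^d$ be continuous. Then there exist pairwise disjoint open sets $A_1,\ldots,A_m\subseteq (0,1)$, each of measure $1/m$, such that
\[
f(A_1)=f(A_2)=\dots=f(A_m).
\]
\end{theorem}

Each $A_i$ is a union of at most countably many intervals. The rest of the segment is a null set containing the boundaries of all the $A_i$, so these sets do belong to $\mathcal J$. The theorem has the following consequence for the model of \cite{bogomolnaia-moulin}.

\begin{theorem}
\label{theorem:envy-free}
Let $(\Omega,\mu)$ be a non-atomic probability space. Let $u_1,\ldots,u_d$ be real functions of a measurable subset of $\Omega$, continuous in the pseudometric $\mu(A\triangle B)$. Then for every positive integer $m$ there is a measurable partition $\Omega=P_1\sqcup\dots\sqcup P_m$ into parts of equal measure such that
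\[
u_l(P_1)=\dots=u_l(P_m)\quad\text{for all } l=1,\ldots,d.
\]
In particular, any number of agents with continuous utilities have an envy-free division of $\Omega$.

If $\Omega$ is a convex body in $\mathbb R^n$, $n\ge 3$, and $\mu$ is the normalized volume, then the parts can be chosen to be connected open sets, up to a null set.
\end{theorem}

These statements are out of reach of the usual methods. One normally passes from primes to all $m$ by cutting into $p$ blocks and then subdividing each block. For a non-additive $f$, the common value obtained in a block is a multi-valued function of that block, and its graph is only a cycle modulo a prime. When $d=1$ this graph separates the ambient space. Separation does not depend on the prime, and this drives the induction in \cite{aak2018,ak-segment}. When $d\ge 2$ there is no separation. A direct test map on the space of partitions does not work either: if $m$ is neither a prime power nor twice a prime power, then every compact Hausdorff space with a free action of the symmetric group $\mathfrak S_m$ maps equivariantly to $\mathbb R^m$ avoiding the diagonal \cite{avvakumov-kudrya2021}.

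Our proof works with a single prime divisor $p$ of $m$. If some finite $p$-group were tiled by $m$ translates of one set, a Borsuk--Ulam theorem for that group would give the result. Counting elements rules this out unless $m$ is a power of $p$. The main new observation is that this obstruction disappears in an inverse limit of $p$-groups, and that a tiling of the limit up to a null set is enough. We build the tiling from a tiling by horizontal and vertical bars, which is an explicit relative of the multi-tower theorem of Prikhod'ko and \c{S}ahin, see \cite{sahin2009}.

To pass to the limit we need a Borsuk--Ulam theorem that is uniform along a tower of $p$-groups, Lemma~\ref{lemma:borsuk-ulam}. This phenomenon is due to Dranishnikov and Levin \cite[Theorems B and 6.2]{dranishnikov-levin2025}, who derived it from the equivariant Sullivan conjecture for use in topological dynamics. We prove the form we need from Carlsson's solution of the Segal conjecture \cite{carlsson1984}, in the spirit of Bartsch's treatment of finite $p$-groups \cite{bartsch1992}.

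Several particular cases of Theorem~\ref{theorem:main} are known with finitely many cuts. For measures this is \cite{alon1987}. For $m=2$ it follows from the Borsuk--Ulam theorem \cite{simmons-su2003}, and for a prime power $m$ it follows from Volovikov's lemma \cite{volovikov1996}, compare \cite{jpz2021}. For $d=1$, if the parts are not required to have equal measures, they can be taken to be segments when $f(\emptyset)=0$, which is only a normalization \cite{ak-segment}. Thus \emph{what we add is the case of several non-additive functions when $m$ is not a prime power.}

The price of this generality is that the number of cuts may be infinite, and we do not know whether finitely many cuts always suffice. In particular, we do not address the question in \cite{ak-segment} on envy-free divisions in which every agent receives a single segment.

\section{Reduction to two lemmas on towers of $p$-groups}

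\begin{definition}
A \emph{tower of $p$-groups} is a sequence of finite $p$-groups $G_0,G_1,G_2,\ldots$, with $G_0$ trivial, together with surjective homomorphisms $\pi_k:G_k\to G_{k-1}$.
\end{definition}

The first lemma says that $m$ translates of one set can tile such groups almost completely, and consistently along the tower. We write $\#T$ for the cardinality of $T$.

\begin{lemma}
\label{lemma:tiles}
Let $p$ be a prime divisor of $m$. There exist a tower of $p$-groups and, for every $k\ge 1$, pairwise disjoint sets $T_{k,1},\ldots,T_{k,m}\subseteq G_k$ such that

$(a)$ every $T_{k,i}$ is a left translate of $T_{k,1}$;

$(b)$ $\pi_{k+1}^{-1}(T_{k,i})\subseteq T_{k+1,i}$ for all $k$ and $i$;

$(c)$ the densities $\tau_k=\#T_{k,1}/\#G_k$ tend to $1/m$ as $k\to\infty$.
\end{lemma}

A \emph{labeling} of the segment by a finite group $G$ is a right-continuous step function $\xi:[0,1)\to G$ with finitely many jumps. The labelings form a metric space $\mathcal L(G)$ with
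\[
\dist(\xi,\eta)=\left|\{s : \xi(s)\neq\eta(s)\}\right|.
\]
The group $G$ acts on $\mathcal L(G)$ by $(g\xi)(s)=g\cdot\xi(s)$. The notation $\xi^{-1}(T)$ always means the preimage of $T\subseteq G$. In a tower, composition with the homomorphism $G_k\to G_j$ defines the \emph{projection} $\mathcal L(G_k)\to\mathcal L(G_j)$ for $j\le k$.

\begin{lemma}[A variant of the theorem of Dranishnikov and Levin]
\label{lemma:borsuk-ulam}
For every tower of $p$-groups and every positive integer $d$ there exist integers $N_1,N_2,\ldots$ with the following property. For every $k\ge 1$ and every continuous $F:\mathcal L(G_k)\to\mathbb R^d$ there is a labeling $\xi\in\mathcal L(G_k)$ such that
\[
F(g\xi)=F(\xi)\quad\text{for all } g\in G_k,
\]
and, for every $1\le j\le k$, the projection of $\xi$ to $\mathcal L(G_j)$ has at most $N_j$ jumps.
\end{lemma}

It is essential that $N_j$ does not depend on $k$. The space $\mathcal J$ is not compact, and this uniformity is what provides a convergent subsequence below.

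\begin{proof}[Proof of Theorem \ref{theorem:main} assuming Lemmas \ref{lemma:tiles} and \ref{lemma:borsuk-ulam}]
The case $m=1$ is trivial, so let $p$ be a prime divisor of $m$. Take the tower from Lemma~\ref{lemma:tiles}. Let $N_j$ be the numbers given by Lemma~\ref{lemma:borsuk-ulam} for this tower and the dimension $d+1$. Consider the maps
\[
F_k:\mathcal L(G_k)\to\mathbb R^d\times\mathbb R,\qquad F_k(\xi)=\left(f\left(\xi^{-1}(T_{k,1})\right),\ \left|\xi^{-1}(\{1\})\right|\right),
\]
where $1$ is the unit of $G_k$. They are continuous because $|\xi^{-1}(T)\triangle\eta^{-1}(T)|\le\dist(\xi,\eta)$ for any $T\subseteq G_k$. Let $\xi_k$ be the labeling that Lemma~\ref{lemma:borsuk-ulam} gives for $F_k$.

We have $(g^{-1}\xi)^{-1}(T)=\xi^{-1}(gT)$. Hence the invariance of the last coordinate of $F_k$ on the orbit of $\xi_k$ means that $\xi_k$ takes every value on a set of measure $1/\#G_k$. By Lemma~\ref{lemma:tiles}(a), the invariance of the other coordinates implies
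\begin{equation}
\label{equation:level-k}
f\left(\xi_k^{-1}(T_{k,1})\right)=\dots=f\left(\xi_k^{-1}(T_{k,m})\right).
\end{equation}

For $1\le j\le k$ let $\xi_{k,j}$ be the projection of $\xi_k$ to $\mathcal L(G_j)$, and put $A^k_{j,i}=\xi_{k,j}^{-1}(T_{j,i})$. These sets have the following properties.
\begin{enumerate}
\item $A^k_{j,i}$ is a union of at most $N_j+1$ intervals.
\item $|A^k_{j,i}|=\tau_j$, since all fibers of $G_k\to G_j$ have the same size.
\item $A^k_{j,1},\ldots,A^k_{j,m}$ are pairwise disjoint.
\item $A^k_{j,i}\subseteq A^k_{j+1,i}$ for $j<k$, by Lemma~\ref{lemma:tiles}(b).
\end{enumerate}

For fixed $j$ and $i$, property (1) describes $A^k_{j,i}$ by $2N_j+2$ endpoints in $[0,1]$, if we allow empty intervals. By the diagonal argument there is a subsequence of the indices $k$ along which these endpoints converge for all $j$ and $i$. Along this subsequence
\[
|A^k_{j,i}\triangle B_{j,i}|\to 0,
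\]
where each $B_{j,i}$ is a finite union of open intervals in $(0,1)$. Properties (2)--(4) pass to the limit up to null sets:
\[
|B_{j,i}|=\tau_j,\qquad |B_{j,i}\cap B_{j,i'}|=0\ \text{ for } i\neq i',\qquad |B_{j,i}\setminus B_{j+1,i}|=0.
\]

Put $A_i=\bigcup_{j\ge 1} B_{j,i}$. This is an open set of measure $\lim_j\tau_j=1/m$. For $i\neq i'$ the intersection $A_i\cap A_{i'}$ is open and null, hence empty. As noted after the statement of the theorem, it follows that $A_i\in\mathcal J$. For $j\le k$ the triangle inequality gives
\[
|A^k_{k,i}\triangle A_i|\le(\tau_k-\tau_j)+|A^k_{j,i}\triangle B_{j,i}|+\left(\frac1m-\tau_j\right).
\]
Let $k\to\infty$ along the subsequence, and then let $j\to\infty$. We see that $\xi_k^{-1}(T_{k,i})=A^k_{k,i}$ tends to $A_i$ in $\mathcal J$. The continuity of $f$ and \eqref{equation:level-k} now give $f(A_1)=\dots=f(A_m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:envy-free}]
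Put $u=(u_1,\ldots,u_d)$. Since $\mu$ is non-atomic, there is a measurable map $\theta:\Omega\to[0,1]$ that takes $\mu$ to the Lebesgue measure. Apply Theorem~\ref{theorem:main} to the continuous map $f(A)=u(\theta^{-1}(\interior A))$. The sets $P_i=\theta^{-1}(A_i)$, with the remaining null set added to $P_1$, form the required partition. When $d=m$, any assignment of these parts to the agents is envy-free.

Now let $\Omega\subset\mathbb R^n$ be a convex body, $n\ge 3$. For an open $A\subseteq(0,1)$ consider the following open subset of the cube $(0,1)^n$:
\[
\widehat A=\{x_1\in A,\ x_3<1/2\}\cup\{x_2\in A,\ x_3>1/2\}\cup\{x_1\in A,\ x_2\in A\}.
\]
Disjoint sets $A$ give disjoint sets $\widehat A$, and the volume of $\widehat A\triangle\widehat B$ equals $|A\triangle B|$. The set $\widehat A$ is connected for non-empty $A$. Indeed, it is the union of the boxes
\[
\{x_1\in I,\ x_3<1/2\},\qquad \{x_2\in J,\ x_3>1/2\},\qquad \{x_1\in I,\ x_2\in J\}
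\]
over all components $I,J$ of $A$, and the third box meets each of the first two.

Take a bi-Lipschitz homeomorphism $\psi:(0,1)^n\to\interior\Omega$, for example a radial one, and put $P(A)=\psi(\widehat{\interior A})$. Theorem~\ref{theorem:main} for the map $A\mapsto\bigl(u(P(A)),\mu(P(A))\bigr)$ gives disjoint connected open sets $P(A_i)$ with equal values of $u$ and $\mu$. They cover $\Omega$ up to a null set.
\end{proof}

\section{Almost tiling a $p$-group by $m$ translates of one set}

In this section we prove Lemma~\ref{lemma:tiles}. Write $m=aq$, where $a\ge 2$ is a power of $p$ and $q$ is not divisible by $p$. Since $p$ is invertible modulo $q$, we can fix a power $L>1$ of $p$ with
\[
L\equiv 1\pmod q.
\]

We first tile the discrete torus $D_k=(\mathbb Z/L^k)^2$, without its two axes, by horizontal and vertical bars of length $q$. For $s\ge 0$ put
\[
R_s=\{r\in\mathbb Z : 1\le r<L^s,\ r\equiv 1 \pmod q\}.
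\]
Since $q$ divides $L^s-1$, we have
\begin{equation}
\label{equation:runs}
\{1,\ldots,L^s-1\}=R_s\sqcup(R_s+1)\sqcup\dots\sqcup(R_s+q-1),
\end{equation}
both sides being empty for $s=0$. For a nonzero $x\in\mathbb Z/L^k$ let $\nu(x)\in\{0,\ldots,k-1\}$ be the largest $s$ such that $x\equiv 0\pmod{L^s}$. For $s\le k$ let $x\bmod L^s$ denote the residue of $x$ in $\{0,\ldots,L^s-1\}$. The bars start at the points of the sets
\begin{align*}
H_k&=\left\{(x,y)\in D_k : y\neq 0,\ \ x\bmod L^{\nu(y)}\in R_{\nu(y)}\right\},\\
V_k&=\left\{(x,y)\in D_k : x\neq 0,\ \ y\bmod L^{\nu(x)+1}\in R_{\nu(x)+1}\right\}.
\end{align*}

\begin{lemma}
\label{lemma:bars}
The $2q$ sets $H_k+(r,0)$ and $V_k+(0,r)$, for $0\le r<q$, are pairwise disjoint, and their union is
\[
D_k^*=\{(x,y)\in D_k : x\neq 0,\ y\neq 0\}.
\]
The preimages of $H_k$ and $V_k$ under the reduction $D_{k+1}\to D_k$ are contained in $H_{k+1}$ and $V_{k+1}$ respectively.
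\end{lemma}

\begin{proof}
Apply \eqref{equation:runs} in each row $y\neq 0$. It shows that the sets $H_k+(r,0)$ are pairwise disjoint and cover precisely the points with $y\neq 0$ and $x\not\equiv 0\pmod{L^{\nu(y)}}$. These are the points of $D_k^*$ with $\nu(x)<\nu(y)$.

In the same way, the sets $V_k+(0,r)$ are pairwise disjoint and cover precisely the points with $x\neq 0$ and $y\not\equiv 0\pmod{L^{\nu(x)+1}}$. These are the points of $D_k^*$ with $\nu(y)\le\nu(x)$. This proves the first assertion.

The second assertion holds because lifting a nonzero element of $\mathbb Z/L^k$ to $\mathbb Z/L^{k+1}$ changes neither $\nu$ nor the residues modulo $L^s$ for $s\le k$.
\end{proof}

\begin{example}
For $m=6$ we may take $p=a=L=3$ and $q=2$, so that the bars are dominoes. The tiling of $D_2^*$ is shown in Figure~\ref{figure:dominoes}. At the next level this pattern is repeated periodically, and new dominoes fill most of the rows and columns left empty.
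\end{example}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.6]
\foreach \x in {1,2,4,5,7,8} {\foreach \y in {1,4,7} {\draw[thick] (\x,\y) rectangle ++(1,2);}}
\foreach \x in {3,6} {\foreach \y in {1,3,5,7} {\draw[thick] (\x,\y) rectangle ++(1,2);}}
\foreach \x in {1,4,7} {\foreach \y in {3,6} {\draw[thick,fill=black!20] (\x,\y) rectangle ++(2,1);}}
\draw[dashed] (0,0) rectangle (9,9);
\foreach \z in {0,...,8} {\node at (\z+0.5,-0.5) {\small $\z$}; \node at (-0.5,\z+0.5) {\small $\z$};}
\end{tikzpicture}
\caption{The torus $(\mathbb Z/9)^2$ without its axes, tiled by $6$ horizontal and $26$ vertical dominoes.}
\label{figure:dominoes}
\end{figure}

So far we have translates of two sets, $H_k$ and $V_k$. We merge them into one set by placing them on different copies of the torus, which the group translates independently.

\begin{proof}[Proof of Lemma \ref{lemma:tiles}]
For $k\ge 1$ put $Z_k=\mathbb Z/a\times D_k$, and call the sets $\{c\}\times D_k$ \emph{sheets}. Let $G_k$ be the group of all permutations of $Z_k$ of the form
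\[
(c,z)\mapsto(c+b,\ z+w_c),\qquad b\in\mathbb Z/a,\quad (w_c)_{c\in\mathbb Z/a}\in (D_k)^a.
\]
This is the wreath product $D_k\wr\mathbb Z/a$. Its order $aL^{2ka}$ is a power of $p$, and it acts transitively on $Z_k$. Reducing the vectors $w_c$ modulo $L^k$ gives a surjective homomorphism $\pi_{k+1}:G_{k+1}\to G_k$, compatible with the reduction $Z_{k+1}\to Z_k$. Together with the trivial group $G_0$ we obtain a tower.

We index the $m$ tiles by the pairs $(b,r)$ with $b\in\mathbb Z/a$ and $0\le r<q$, the first pair being $(0,0)$. Put
\[
S_k^{b,r}=\Bigl(\{b\}\times\bigl(H_k+(r,0)\bigr)\Bigr)\cup\Bigl(\{b+1\}\times\bigl(V_k+(0,r)\bigr)\Bigr)\subseteq Z_k.
\]
The sheets $0$ and $1$ are distinct because $a\ge 2$. So there is an element $g_{b,r}\in G_k$ with the given $b$, with $w_0=(r,0)$ and $w_1=(0,r)$, and with all other $w_c$ zero. It satisfies $S_k^{b,r}=g_{b,r}S_k^{0,0}$.

On the sheet $c$, the tiles $S_k^{c,r}$ occupy the sets $H_k+(r,0)$, the tiles $S_k^{c-1,r}$ occupy the sets $V_k+(0,r)$, and no other tile is present. By Lemma~\ref{lemma:bars}, the $m$ tiles therefore partition $\mathbb Z/a\times D_k^*$. By the same lemma, the preimage of $S_k^{b,r}$ in $Z_{k+1}$ is contained in $S_{k+1}^{b,r}$.

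Finally, let $o=(0,(0,0))\in Z_k$ and put
\[
T_{k,(b,r)}=\{g\in G_k : g(o)\in S_k^{b,r}\}.
\]
These sets are pairwise disjoint, and $T_{k,(b,r)}=g_{b,r}T_{k,(0,0)}$, which is (a). The maps $g\mapsto g(o)$ commute with the reductions, which gives (b). By transitivity, all fibers of $g\mapsto g(o)$ have the same size. Hence
\[
\tau_k=\frac1m\cdot\frac{\#D_k^*}{\#D_k}=\frac1m\left(1-L^{-k}\right)^2,
\]
which gives (c).
\end{proof}

\section{Parametrizing the labelings of a segment}

For Lemma~\ref{lemma:borsuk-ulam} we need compact families of labelings in which the jumps at each level of the tower are counted separately.

For a finite group $G$ let $E_nG=G*\dots*G$ be the join of $n+1$ copies of $G$, with the diagonal left action. The union of the increasing sequence of these complexes is a contractible free $G$-complex $EG$. To a point $x=t_0g_0+\dots+t_ng_n$ of $E_nG$ we assign the labeling $\eta_x$ that takes the values $g_0,\ldots,g_n$ on consecutive intervals of lengths $t_0,\ldots,t_n$. This is the usual parametrization from necklace splitting. The map $x\mapsto\eta_x$ is continuous and equivariant, and $\eta_x$ has at most $n$ jumps.

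Given a tower and non-negative integers $n_1,n_2,\ldots$, let $Q_0$ be a point and put
\[
Q_k=Q_{k-1}\times E_{n_k}G_k=E_{n_1}G_1\times\dots\times E_{n_k}G_k.
\]
The group $G_k$ acts on the $j$th factor through $G_k\to G_j$, and this makes $Q_k$ a finite $G_k$-CW complex.

\begin{lemma}
\label{lemma:parametrization}
There are continuous $G_k$-equivariant maps $\Xi_k:Q_k\to\mathcal L(G_k)$ such that, for $1\le j\le k$, the projection to $\mathcal L(G_j)$ of any labeling in $\Xi_k(Q_k)$ has at most $n_1+\dots+n_j$ jumps.
\end{lemma}

\begin{proof}
There is only one map $\Xi_0$. Suppose that $\Xi_{k-1}$ is defined. Choose a map of sets $\sigma:G_{k-1}\to G_k$ with $\pi_k\circ\sigma=\mathrm{id}$, and put
\[
\lambda:G_{k-1}\times G_k\to G_k,\qquad \lambda(\alpha,\beta)=\beta\cdot\sigma\left(\pi_k(\beta)^{-1}\alpha\right).
\]
Direct substitution shows that
\[
\pi_k(\lambda(\alpha,\beta))=\alpha,\qquad \lambda(\pi_k(g)\alpha,\,g\beta)=g\lambda(\alpha,\beta)\quad\text{for } g\in G_k.
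\]
For $y\in Q_{k-1}$ and $x\in E_{n_k}G_k$ define
\[
\Xi_k(y,x)(s)=\lambda\bigl(\Xi_{k-1}(y)(s),\ \eta_x(s)\bigr),\qquad s\in[0,1).
\]
The second identity for $\lambda$ makes $\Xi_k$ equivariant. It is continuous because
\[
\dist\bigl(\Xi_k(y,x),\Xi_k(y',x')\bigr)\le\dist\bigl(\Xi_{k-1}(y),\Xi_{k-1}(y')\bigr)+\dist(\eta_x,\eta_{x'}).
\]
Every jump of $\Xi_k(y,x)$ is a jump of $\Xi_{k-1}(y)$ or of $\eta_x$, which gives the bound for $j=k$. By the first identity for $\lambda$, the projection of $\Xi_k(y,x)$ to $\mathcal L(G_{k-1})$ is $\Xi_{k-1}(y)$. This gives the bounds for $j<k$ by induction.
\end{proof}

\section{Proof of Lemma \ref{lemma:borsuk-ulam}}

We choose the numbers $n_k$ one at a time, so that a certain Euler class stays nonzero on $Q_k$. The class is taken in equivariant stable cohomotopy modulo $p$. We refer to \cite{lms1986} for the standard facts about equivariant spectra.

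Let $G$ be a finite group and let $\rho=\mathbb R[G]$ be its regular representation. For a finite-dimensional real representation $W$ let $S^W$ be its one-point compactification, based at infinity. For based finite $G$-CW complexes $Y$ and $Z$ the group of stable equivariant maps is
\[
\{Y,Z\}_G=\varinjlim_{r}\,[Y\wedge S^{r\rho},\,Z\wedge S^{r\rho}]_G,
\]
where the brackets denote based equivariant homotopy classes. Let $M=S^1\cup_p D^2$ be the Moore space obtained by attaching a disc to the circle by a map of degree $p$, with the trivial action.

\begin{definition}
Let $X$ be a finite $G$-CW complex and let $X_+$ be $X$ with a disjoint base point. The \emph{Euler class}
\[
e_G(X,W)\in\{X_+\wedge S^1,\ S^W\wedge M\}_G
\]
is the smash product of the based map $X_+\to S^W$ that sends $X$ to $0\in W$ and the inclusion $S^1\subset M$.
\end{definition}

Under an equivariant map $X'\to X$, the class $e_G(X,W)$ pulls back to $e_G(X',W)$.

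\begin{claim}
\label{claim:zero}
If $e_G(X,W)\neq 0$, then every continuous equivariant map $\Phi:X\to W$ has a zero.
\end{claim}

\begin{proof}
If $\Phi$ has no zero, then $(x,t)\mapsto t\Phi(x)$, for $t\in[0,\infty]$, is an equivariant homotopy in $S^W$ from the zero map to the base point. Hence $e_G(X,W)=0$.
\end{proof}

Moving one level up the tower takes two steps. In the first we enlarge the group and keep the space.

\begin{claim}
\label{claim:fixed-points}
Let $K$ be a normal subgroup of $G$ that acts trivially on $X$, and let $W^K$ be the subspace of $K$-fixed vectors. If $e_{G/K}(X,W^K)\neq 0$, then $e_G(X,W)\neq 0$.
\end{claim}

\begin{proof}
Suppose that $e_G(X,W)=0$. Then for some $r$ the map
\[
X_+\wedge S^1\wedge S^{r\rho}\to S^W\wedge M\wedge S^{r\rho}
\]
defining this class is $G$-equivariantly null-homotopic. Restrict the null-homotopy to the $K$-fixed points. We obtain a $G/K$-equivariant null-homotopy of the corresponding map
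\[
X_+\wedge S^1\wedge S^{r\rho^K}\to S^{W^K}\wedge M\wedge S^{r\rho^K}.
\]
Since $\rho^K$ is the regular representation of $G/K$, this means that $e_{G/K}(X,W^K)=0$.
\end{proof}

In the second step we multiply the space by a finite free complex. For a genuine $G$-spectrum $Y$ and $t\in\mathbb Z$, let $h_G^t(Y)$ be the group of morphisms $Y\to\Sigma^{t-1}\Sigma^\infty M$ in the $G$-equivariant stable homotopy category. This is equivariant stable cohomotopy with coefficients $\mathbb Z/p$. In this notation
\[
e_G(X,W)\in h_G^0(X_+\wedge S^{-W}).
\]
The only deep result we use is the Segal conjecture for $p$-groups.

\begin{theorem}[Carlsson \cite{carlsson1984}, see also \cite{ahjm1988}]
\label{theorem:carlsson}
For every finite $p$-group $G$, the map from the fixed points of the $G$-equivariant sphere spectrum to its homotopy fixed points is an equivalence after $p$-completion. Equivalently, the projection $EG_+\to S^0$ induces isomorphisms $h_G^t(S^0)\to h_G^t(EG_+)$ for all $t\in\mathbb Z$.
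\end{theorem}

\begin{claim}
\label{claim:free}
If $G$ is a finite $p$-group and $e_G(X,W)\neq 0$, then $e_G(X\times E_nG,W)\neq 0$ for some $n$.
\end{claim}

\begin{proof}
Consider the natural map
\begin{equation}
\label{equation:completion}
h_G^*(Y)\to h_G^*(Y\wedge EG_+).
\end{equation}
For an orbit $Y=(G/H)_+$ this is the map $h_H^*(S^0)\to h_H^*(EG_+)$. Since $EG$ is also a model of $EH$, it is an isomorphism by Theorem~\ref{theorem:carlsson} for $H$. By induction on cells and the five lemma, \eqref{equation:completion} is an isomorphism for every finite $G$-spectrum $Y$.

The spectrum $S^{-W}$ is finite, because it is dual to the finite complex $S^W$ and the orbits of a finite group are self-dual. So we may take $Y=X_+\wedge S^{-W}$, and $e_G(X,W)$ has a nonzero image in $h_G^0(Y\wedge EG_+)$.

The equivariant stable homotopy groups of spheres are finitely generated, by the tom Dieck splitting. Hence the groups $h_G^t$ are finite on orbits, and therefore on all finite $G$-spectra, including $Y\wedge(E_nG)_+$. The $\varprojlim^1$ term of the Milnor exact sequence thus vanishes, and
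\[
h_G^0(Y\wedge EG_+)=\varprojlim_n\, h_G^0\bigl(Y\wedge(E_nG)_+\bigr).
\]
So the image of $e_G(X,W)$ in $h_G^0(Y\wedge(E_nG)_+)$ is nonzero for some $n$. This image is the pullback of $e_G(X,W)$ to $X\times E_nG$, which is $e_G(X\times E_nG,W)$.
\end{proof}

Now fix the tower and the dimension $d$ from the statement of the lemma. Put
\[
W_k=\Bigl\{w:G_k\to\mathbb R^d : \sum_{g\in G_k}w(g)=0\Bigr\},
\]
with $G_k$ acting by $(\gamma w)(g)=w(\gamma^{-1}g)$.

\begin{claim}
\label{claim:tower}
The numbers $n_1,n_2,\ldots$ can be chosen so that $e_{G_k}(Q_k,W_k)\neq 0$ for all $k\ge 0$.
\end{claim}

\begin{proof}
For $k=0$ the group is trivial, $Q_0$ is a point, and $W_0=0$. The Euler class is the stable class of the inclusion $S^1\subset M$. It is nonzero because this inclusion is nonzero in first homology.

Suppose that $n_1,\ldots,n_{k-1}$ are chosen and $e_{G_{k-1}}(Q_{k-1},W_{k-1})\neq 0$. The kernel $K$ of $\pi_k$ acts trivially on $Q_{k-1}$. The $K$-fixed vectors of $W_k$ are the functions with zero sum that factor through $\pi_k$. So $W_k^K\cong W_{k-1}$ as representations of $G_k/K=G_{k-1}$. Claim~\ref{claim:fixed-points} gives $e_{G_k}(Q_{k-1},W_k)\neq 0$. Claim~\ref{claim:free} then gives $n_k$ with $e_{G_k}(Q_{k-1}\times E_{n_k}G_k,W_k)\neq 0$, as required.
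\end{proof}

Fix these numbers, which depend only on the tower and on $d$, and put $N_j=n_1+\dots+n_j$. Given a continuous $F:\mathcal L(G_k)\to\mathbb R^d$, define the test map $\Phi:Q_k\to W_k$ by
\[
\Phi(x)(g)=F\bigl(g^{-1}\Xi_k(x)\bigr)-\frac{1}{\#G_k}\sum_{g'\in G_k}F\bigl(g'\,\Xi_k(x)\bigr),
\]
where $\Xi_k$ is the map from Lemma~\ref{lemma:parametrization}. The equivariance of $\Xi_k$ gives $\Phi(\gamma x)(g)=\Phi(x)(\gamma^{-1}g)$, so $\Phi$ is equivariant. By Claims~\ref{claim:tower} and~\ref{claim:zero} it vanishes at some point $x$. Then $F$ is constant on the orbit of $\xi=\Xi_k(x)$. By Lemma~\ref{lemma:parametrization}, the projection of $\xi$ to $\mathcal L(G_j)$ has at most $N_j$ jumps for every $1\le j\le k$. This proves Lemma~\ref{lemma:borsuk-ulam}, and with it Theorems~\ref{theorem:main} and~\ref{theorem:envy-free}. \qed

\begin{remark}
The numbers $N_j$ do not depend on $f$. So for every $\varepsilon>0$ the proof of Theorem~\ref{theorem:main} gives a number $N$, depending only on $\varepsilon$, $m$, and $d$, such that at most $N$ components of the sets $A_i$ have total length greater than $1-\varepsilon$. Claim~\ref{claim:free} gives no explicit estimate for $N$.
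\end{remark}

\end{document}
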